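# Computing the equivariant categorical Gromov–Witten classes of an elliptic curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the topological conformal field theory of the derived category of an elliptic curve, in every genus, for all insertions, and equivariantly for the braid group of spherical twists. It equals the family Gromov–Witten theory of the universal elliptic curve over the moduli spaces of smooth curves. Every cuspidal Hecke eigenform of level one appears as a genus one invariant of the category, and the theory takes non-tautological values in every positive genus.

## 1. Introduction

**1.1.** Kontsevich [Kon] proposed that curve counts should be recoverable from a Calabi–Yau category. The construction of Costello [Cos1, Cos2] and Kontsevich–Soibelman [KS] has two stages. The category first determines a topological conformal field theory, and hence cohomology classes on the moduli spaces $M^{\rm fr}_{g,n}$ of smooth curves with framed marked points. A splitting of the Hodge filtration then turns this theory into numbers [CT2].

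**1.2.** For an elliptic curve, Căldăraru and Tu [CT1] computed the number with $g=n=1$ and found $-E_2(\tau)/24$. Computations in all genera are known for the ground field and for products of Clifford algebras [Tu, AT, HY]. For threefolds the numbers satisfy the holomorphic anomaly equations [ShT]. Li [Li] proved mirror symmetry for elliptic curves in all genera using BCOV theory, which is not defined from the category.

These results concern the numbers. We compute the cohomology classes, and we keep track of the symmetries of the category.

**1.3.** A group acting on a category makes its field theory equivariant. Homological mirror symmetry matches autoequivalences with symplectomorphisms, so the equivariant theory should be mirror to Gromov–Witten theory in families.

Let $E=\mathbb C^\times/q^{\mathbb Z}$, with $q=e^{2\pi i\tau}$. The braid group $\Gamma=B_3$ acts on $D^b(E)$ through the twists in the structure sheaf and in a skyscraper sheaf. We identify $HH^\bullet(E)$ with the cohomology $H$ of the mirror torus $\check E$, on which $\Gamma$ acts through $SL_2(\mathbb Z)$. Let $\xi\in H^2$ be the point class. We scale the Calabi–Yau structure so that the sphere with insertion $\xi$ has value $1$. The equivariant field theory gives classes
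$$\Omega^B_{g,n}(\tau)\in H^\bullet\big(M^{\rm fr}_{g,n}\times B\Gamma;\ (H^{\otimes n})^\vee\big).$$
Operations with outputs are obtained from these by duality.

Let $\mathcal A_1$ be the moduli stack of complex structures on $\check E$. Degree $d$ maps to the fibers of its universal curve give classes $\Omega^A_{g,n,d}$ on $M_{g,n}\times\mathcal A_1$ with the same coefficients. We pull them back to $M^{\rm fr}_{g,n}\times B\Gamma$. Our main result compares the two.

**Theorem 1.4.** *For $n\ge1$ and $2g-2+n>0$,*
$$\Omega^B_{g,n}(\tau)=\sum_{d\ge0}\Omega^A_{g,n,d}\,q^d.$$

**1.5.** In the equivariant theory one may insert any class in $H_\bullet(\Gamma;H^{\otimes n})$. By Eichler–Shimura theory, a level one cusp form $f$ of weight $k+2$ gives a class $c_f\in H_1(\Gamma;\operatorname{Sym}^kH^1)$. It also gives a holomorphic form $\omega_f=f(\sigma)\,d\sigma\,dz_1\cdots dz_k$ on $M_{1,k+1}$.

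**Theorem 1.6.** *If $f$ is a normalized cuspidal Hecke eigenform of weight $k+2$, then*
$$\Omega^B_{1,k+1}(\xi\otimes c_f)=\pm f(\tau)\,[\omega_f],$$
*and $[\omega_f]\ne0$ in $H^{k+1}(M^{\rm fr}_{1,k+1})$. The sign depends only on $k$.*

Thus the insertion $\xi$ of [CT1], followed by ten odd insertions, produces Ramanujan's $\Delta(\tau)$.

**Theorem 1.7.** *Let $g\ge1$. For every sufficiently large even $k$ there is a cusp form $f$ of weight $k+2$ such that*
$$\Omega^B_{g,k+1}(\xi\otimes c_f)\in H^{2g-1+k}(M^{\rm fr}_{g,k+1})$$
*is non-zero for all $\tau$ outside a discrete set. This class is pulled back from a class of odd degree on $M_{g,k+1}$, which is therefore not tautological.*

**1.8.** To our knowledge these are the first non-tautological classes obtained from a smooth and proper Calabi–Yau category and its symmetries. The non-tautological field theories of [PZ] are constructed formally. Equivariance is essential here: by Theorem 1.4 and [Jan, Ion], the classes of positive genus vanish on restriction to a point of $B\Gamma$.

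Our results concern the first stage of Costello's construction. We choose no splitting of the Hodge filtration and make no claim about the boundary of $\overline M_{g,n}$. In particular we do not recover the number computed in [CT1].

**1.9.** The A-model in Theorem 1.4 is studied in [GL, Obe]. Its relation to the theta series of Kudla–Millson [KM], and the use of Thom forms to represent it, appear in [GLS, GGI].

Several ingredients of our B-model computation also have precedents.

- The Heisenberg group of autoequivalences goes back to Mukai [Muk] and Polishchuk [Pol].
- Rezk [Rez] obtains theta line bundles from extensions of this kind.
- Theta classes for indefinite polarizations are studied in [Zha, Kal].
- Kings–Sprang [KSp] construct equivariant classes from the cohomology of the Poincaré bundle.
- Zagier's formula [Zag], which expresses the periods of eigenforms through two Kronecker functions, suggested the genus one case.

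The new step is to show that the categorical partition function is an indefinite theta class, and that this class determines all insertions.

**1.10. Outline of the paper.** Section 2 describes the A-model, and Section 3 rewrites it in coherent cohomology. Section 4 defines the B-model, and Section 5 gives the plan of the computation. Sections 6 and 7 carry it out. Section 8 proves Theorems 1.6 and 1.7.

**1.11. Standing assumptions.** The ground field is $\mathbb C$, moduli spaces are stacks, and gradings are cohomological. We define the field theory by Lurie's form of Costello's construction, the two-dimensional cobordism hypothesis (Theorem 4.1). We take it as an input; its proof in [Lur] is presented as a detailed outline. We do not compare it at chain level with the ribbon graph formulas. See [BSZ] for the relation between the two approaches.

## 2. The classical classes

In this section we express all the classes $\Omega^A$ through one series.

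**2.1.** Write $\check E=N_{\mathbb R}/N$, where $N$ is a lattice with oriented basis $a_1,a_2$. Poincaré duality identifies $H$ with $\bigwedge^\bullet N_{\mathbb C}$, and $\xi=a_1a_2$. Let $\varepsilon:H\to\mathbb C$ be the coefficient of $\xi$.

Let $\Sigma$ be a closed oriented surface of genus $g$, and put $V=H^1(\Sigma,\mathbb Z)$. Homotopy classes of maps $\Sigma\to\check E$ form the lattice
$$\Lambda=V\otimes N.$$
The degree is a quadratic form $Q$ on $\Lambda$. Its bilinear form $(\ ,\ )$ is even and unimodular, and is a sum of $2g$ hyperbolic planes.

Let $\mathrm{Mod}$ be the mapping class group of $\Sigma$ relative to a disk $D_1$ around the first marked point $p_1$. The group $\Pi=\mathrm{Mod}\times\Gamma$ acts on $\Lambda$ through $Sp(V)\times SL(N)$.

**2.2.** Let $\mathcal T$ be the product of the Teichmüller spaces of $(\Sigma,p_1)$ and $\check E$. At each point of $\mathcal T$, an element $\varphi\in\Lambda_{\mathbb R}$ has a holomorphic and an antiholomorphic part, and
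$$Q(\varphi)=|\varphi^{1,0}|^2-|\varphi^{0,1}|^2 .$$
The part $\varphi^{0,1}$ is a holomorphic section of the rank $g$ bundle $\mathcal N=H^1(\Sigma,\mathcal O)\otimes T_0\check E$.

For $\varphi\in\Lambda$, its zero locus $C_\varphi$ is the space of holomorphic maps of class $\varphi$ sending $p_1$ to $0$. The Cauchy–Riemann equation for these maps is affine linear with cokernel $\mathcal N$. Hence the virtual class $[C_\varphi]$ is the localized Euler class of $\varphi^{0,1}$; compare [GL, §2].

For fixed $Q(\varphi)$ the loci $C_\varphi$ are locally finite. We may therefore define
$$\vartheta(x)=\sum_{\varphi\in\Lambda}q^{Q(\varphi)}e^{(\varphi,x)}[C_\varphi]\in H^{2g}(\Pi;\mathbb C[[x]]),\qquad x\in\Lambda_{\mathbb C}.$$
Its Taylor coefficients in $x$ converge for $|q|<1$, by the proof of Proposition 3.2. For $g=0$ we have $\vartheta=1$.

**2.3.** Let $R_n$ be the free graded commutative algebra on variables $\eta_i^1,\eta_i^2$ of degree $-1$, for $1\le i\le n$. Put $\eta_i=\eta_i^1a_1+\eta_i^2a_2$. Evaluation on $e^{\eta_1}\otimes\cdots\otimes e^{\eta_n}$ identifies $(H^{\otimes n})^\vee$ with $R_n$.

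The divisor $p_i-p_1$ on the universal curve has degree zero on the fibers. Let $\nu_i\in H^1(M_{g,n};V)$ be its Leray component, the Abel–Jacobi class.

**Proposition 2.4.** *We have*
$$\sum_d q^d\,\Omega^A_{g,n,d}(e^{\eta_1},\dots,e^{\eta_n})=\varepsilon\big(e^{\sum\eta_i}\big)\ \vartheta\Big(\sum\nu_i\otimes\eta_i\Big).$$

*Proof.* The space of all maps of class $\varphi$ is $C_\varphi\times\check E$, and the second projection is $\mathrm{ev}_1$. The map $\mathrm{ev}_i-\mathrm{ev}_1$ is the Abel–Jacobi section followed by $\varphi$. So for $a\in H^1$,
$$\mathrm{ev}_i^*a=\mathrm{ev}_1^*a\pm(\varphi,\nu_i\otimes a),$$
with a universal sign. Exponentiate, integrate over $\check E$, and sum over $\varphi$. The sign disappears because $[C_{-\varphi}]=[C_\varphi]$. ∎

## 3. An indefinite theta class

We now show that $\vartheta$ is the Taylor series of a coherent cohomology class on a power of $E$.

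**3.1.** Put $T=\Lambda\otimes\mathbb C^\times$ and $X=\Lambda\otimes E=T/q^\Lambda$. For $t=e^x\in T$ write $t^\varphi=e^{(\varphi,x)}$. Let $L_Q$ be the $\Pi$-equivariant line bundle on $X$ whose sections are the functions satisfying
$$F(q^\lambda t)=q^{-Q(\lambda)}t^{-\lambda}F(t),\qquad\lambda\in\Lambda.$$
This description trivializes $L_Q$ near the origin.

Choose the first half $\alpha_1,\dots,\alpha_g$ of a symplectic basis of $V$. The sublattice $\Lambda_1=\bigoplus\alpha_i\otimes N$ is maximal isotropic, so $L_Q$ is also trivialized on
$$X_1=\Lambda_1\otimes E=(N\otimes E)^g.$$
Let $\zeta\in H^1(E,\mathcal O)$ be the class of the cocycle $q^m\mapsto m$. Let $\zeta_1,\zeta_2$ be its pullbacks to $N\otimes E=E^2$.

**Proposition 3.2.** *The complex $R\Gamma(X,L_Q)$ has one-dimensional cohomology, in degree $2g$. There is a class $\Theta\in H^{2g}_\Pi(X,L_Q)$ whose Taylor series at the origin is $\vartheta$, and whose restriction to $X_1$ is $(\zeta_1\zeta_2)^{\boxtimes g}$.*

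*Proof.* For a hyperbolic plane, $L_Q$ is the Poincaré bundle on $E^2$. Its cohomology is a line in degree one [Mum, §13]. The Künneth formula gives the first claim.

Choose a $\Pi$-invariant Thom form $\mathsf U$ of $\mathcal N$, supported in the unit disk bundle. On $\mathcal T\times\Lambda_{\mathbb R}$, with coordinate $v$ on the second factor, consider the sections $s_\varphi=(\varphi+v)^{0,1}$. Set
$$\Phi(v,t)=\sum_{\varphi\in\Lambda}q^{Q(\varphi)}\,t^\varphi\,s_\varphi^*\mathsf U .$$
Over a compact set, $|\varphi^{0,1}|$ is bounded on the non-zero terms. Hence $Q(\varphi)\ge c|\varphi|^2-c'$ with $c>0$. The forms $s_\varphi^*\mathsf U$ and their derivatives grow polynomially in $\varphi$. So $\Phi$ is a closed $\Pi$-invariant $2g$-form with values in $\mathcal O(T)$. Reindexing the sum gives
$$\Phi(v+\lambda,q^\lambda t)=q^{-Q(\lambda)}t^{-\lambda}\Phi(v,t).$$
Since $\mathcal T\times\Lambda_{\mathbb R}$ is contractible and $T$ is Stein, $\Phi$ defines a class
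$$\Theta\in H^{2g}(\Lambda\rtimes\Pi;\mathcal O(T))=H^{2g}_\Pi(X,L_Q).$$

To find its Taylor series, restrict to the subgroup $\Pi$, put $v=0$, and expand in $x$. The form $s_\varphi^*\mathsf U$ then represents $[C_\varphi]$, and we obtain $\vartheta$.

The constant term in $t$ identifies $H^{2g}(X_1,\mathcal O)$ with $H^{2g}(\Lambda_1;\mathbb C)$. The character $t^\varphi$ is trivial on $\Lambda_1\otimes\mathbb C^\times$ exactly when $\varphi\in\Lambda_1^\perp=\Lambda_1$. So $\Theta|_{X_1}$ is $(\zeta_1\zeta_2)^{\boxtimes g}$ times
$$\int_{\Lambda_{1,\mathbb R}/\Lambda_1}\ \sum_{\varphi\in\Lambda_1}s_\varphi^*\mathsf U=\int_{\Lambda_{1,\mathbb R}}s_0^*\mathsf U .$$
This integral is $1$, because $s_0$ maps $\Lambda_{1,\mathbb R}=(T_0\check E)^g$ to the fiber of $\mathcal N$ by a complex linear isomorphism. ∎

## 4. The field theory formalism

This section defines $\Omega^B$. The input is the following result.

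**Theorem 4.1** ([Lur, Theorems 2.4.18 and 2.4.26, Remark 4.2.7]). *Let $R$ be a commutative dg algebra. Let a space $B$ carry a local system of smooth and proper $R$-linear dg categories $\mathcal D$ with non-degenerate $S^1$-invariant traces $HH_\bullet(\mathcal D)\to R$. These data determine a fully extended two-dimensional field theory $\mathcal Z$, for oriented manifolds with a map to $B$, whose value on points is $\mathcal D$. It is natural in $B$ and $R$, and compatible with tensor products.*

Besides gluing, we use three formal properties of such a theory.

- (a) A circle with monodromy $\gamma$ has value $HH_\bullet(\mathcal D,\gamma)$. For a constant map, the trace identifies this value with the algebra $HH^\bullet(\mathcal D)$.
- (b) A map $(D^2,\partial D^2)\to(B,*)$ defines an automorphism of the identity functor. The value of the disk is this automorphism, viewed in $HH^\bullet(\mathcal D)$.
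- (c) The value of a torus, viewed as a loop of circles, is the supertrace of the monodromy.

**4.2.** The trace of $\mathcal C=D^b(E)$ has degree $-1$. It is the truncation of the cyclic complex onto its top cohomology $H^1(E,\mathcal O)$. It is therefore coherently invariant under any smooth group that acts trivially on this line.

We remove the degree shift with a Clifford algebra, as in [AT]. Let $\mathrm{Cl}=\mathbb C[y^{\pm1}]$ be the associative algebra with $|y|=1$, viewed over $\mathbb C[\beta^{\pm1}]$, where $\beta=y^2$. It is an Azumaya algebra whose Hochschild homology is an odd line, and $y^{-1}\mapsto1$ is a non-degenerate trace of degree $1$. We apply Theorem 4.1 to $\mathcal C\otimes\mathrm{Cl}$. The state space is $HH^\bullet(E)[\beta^{\pm1}]$.

**Lemma 4.3.** *In any family, the value of a closed connected surface of genus $g$ with insertions $s_i\in HH^\bullet(E)$ is $\beta^{1-g}$ times a class of degree $2g-2+\sum|s_i|$.*

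*Proof.* The substitution $y\mapsto cy$, $\beta\mapsto c^2\beta$ preserves the category and rescales its trace. Rescaling the trace tensors the theory with that of the algebra $\mathbb C$ with a rescaled trace. The latter theory is defined over $\mathbb C$, so its values are constants $c^{\pm\chi(\Sigma)}$. The sphere, whose value on $HH^2$ is a non-zero multiple of $\beta$, shows that the exponent is $+\chi(\Sigma)$. Hence only $\beta^{\chi(\Sigma)/2}$ occurs. ∎

From now on we omit $\beta$.

**4.4.** Identify $\operatorname{Pic}^0(E)$ with $E$, and write
$$G=E\times\operatorname{Pic}^0(E)=N\otimes E .$$
The coordinate $\log t$ on $E$ gives $HH^1(E)=\operatorname{Lie}G=N_{\mathbb C}$, and so $HH^\bullet(E)=H$. The orientation of $N$ is fixed in Lemma 6.5. We scale the trace so that the sphere with one insertion is $\varepsilon$. This is the counterpart of the choice of volume form $2\pi i\,dz$ in [CT1].

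The two spherical twists satisfy the braid relation [ST]. They fix the line $H^1(E,\mathcal O)\subset HH_\bullet(E)$, since a twist changes a Hochschild class only by a multiple of a Chern character. The only higher homotopy group of the space of autoequivalences is $\pi_1=\mathbb C^\times$, and $H^2(\Gamma;\mathbb C^\times)=H^3(\Gamma;\mathbb C^\times)=0$. So $\Gamma$ acts coherently, in a unique way. Its action on $G$ is through $SL(N)$ [Muk].

A central element of $\Gamma$ acts on $N$ by $-1$, and $\Gamma$ has the homology of a circle. Thus
$$H^\bullet(\Gamma;N_{\mathbb C})=0,\qquad H^{\ge2}(\Gamma;\mathbb C)=0. \tag{1}$$
By (1), the Hochschild cochain complex is equivariantly equivalent to $H$, and its equivariant endomorphisms are determined by their effect on cohomology.

We define $\Omega^B_{g,n}$ to be the value of the theory over $B\Gamma$ on the universal surface of genus $g$ with $n$ incoming boundary circles.

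## 5. Plan of the computation

We enlarge the theory by allowing flat bundles for the connected group of autoequivalences. There are then three steps.

1. An insertion $e^\eta$ is the same as infinitesimal curvature $\eta$ concentrated in a disk (Lemma 6.3).
2. As the flat bundle varies, the partition function lies in $R\Gamma(X,L_Q)$. This complex is a shifted line, so the equivariant partition function is a multiple of $\Theta$. One trace computes the multiple (Proposition 7.1).
3. Moving all the curvature to $p_1$ creates the holonomy $\sum\nu_i\otimes\eta_i$. This gives the formula of Proposition 2.4.

## 6. The Heisenberg group

In this section we describe the connected symmetries of $\mathcal C$ and their flat bundles. Stacks are evaluated on connective commutative dg algebras $R$.

**6.1.** Let $\mathcal G$ be the smooth group stack of functors $\mathcal F\mapsto\mathcal L\otimes t_x^*\mathcal F$, where $t_x$ is a translation and $\deg\mathcal L=0$. It is a central extension
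$$1\to B\mathbb G_m\to\mathcal G\to G\to1 .$$
It is the identity component of the underived stack of autoequivalences [Rou], so $\Gamma$ acts on it by conjugation. Since $G$ is proper and connected, $\mathcal G$ preserves the trace.

Apply Theorem 4.1 to $B(\mathcal G(R)\rtimes\Gamma)$ for all $R$. We obtain a $\Gamma$-equivariant theory for surfaces with flat $\mathcal G$-bundles.

Let $\widehat G$ be the formal completion of $G$. The logarithm identifies it with the additive formal group of $N_{\mathbb C}$.

**Lemma 6.2.** *The inclusion $\widehat G\to G$ lifts to a $\Gamma$-equivariant homomorphism $\widehat G\to\mathcal G$.*

*Proof.* The reduced cohomology of $B\widehat G$ with coefficients in $\mathbb G_m$ is $\bigwedge^{\ge1}N_{\mathbb C}^\vee$, again by the logarithm. The obstruction to a lift lies in $\bigwedge^3N_{\mathbb C}^\vee=0$. The components of the space of lifts form a torsor under the line $\bigwedge^2N_{\mathbb C}^\vee$, and each component is a $K(N_{\mathbb C}^\vee,1)$.

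The group $\Gamma$ acts on this torsor by translations, hence through $\Gamma^{\rm ab}=\mathbb Z$. The element of $\Gamma$ which acts as the shift $[2]$ centralizes $\mathcal G$ and has non-zero image in $\Gamma^{\rm ab}$. So every component is fixed. The remaining obstruction lies in $H^2(\Gamma;N_{\mathbb C}^\vee)$, which vanishes by (1). ∎

Fix such a lift. The derived loop group $\Omega\widehat G$ is $\operatorname{Spec}R_1$. Its universal point $\eta$ defines a $\widehat G$-bundle on the disk, trivialized on the boundary. We call it the bundle of *curvature* $\eta$.

**Lemma 6.3.** *The disk of curvature $\eta$ has value $e^\eta$, equivariantly for $\Gamma$.*

*Proof.* The value $u(\eta)\in R_1\otimes H$ is an equivariant endomorphism of $H$. By (1) it suffices to compute it non-equivariantly. Property (b) gives $u(\eta+\eta')=u(\eta)u(\eta')$. Its linear term is the identification $\operatorname{Lie}G=HH^1(E)$. Hence $u(\eta)=e^\eta$. ∎

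**6.4.** Let $\mathcal X$ be the underived stack of flat $\mathcal G$-bundles on $\Sigma$ trivialized on $D_1$. It carries an action of $\Pi$. A point of $\mathcal X$ consists of $2g$ elements of $\mathcal G$ and a trivialization of their product of commutators.

This product lies in $B\mathbb G_m$ and depends only on the images of the elements in $G$, that is, on a point of $V\otimes G=X$. So $\mathcal X$ is a $\mathbb G_m^{2g}$-gerbe over a $\mathbb G_m$-torsor over $X$. The structure group of the torsor acts by gluing in a disk that carries a scalar automorphism of the identity functor. This action commutes with $\Pi$.

Let $L$ be the line bundle on $X$ of functions of weight one. Then, equivariantly,
$$R\Gamma(\mathcal X,\mathcal O)=\bigoplus_{j\in\mathbb Z}R\Gamma(X,L^j).$$

**Lemma 6.5.** *For one orientation of $N$, independent of $g$, there is a $\Pi$-equivariant isomorphism $L\cong L_Q$ respecting the trivializations at the origin.*

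*Proof.* Let $P$ be the Poincaré bundle. The line bundle $t_x^*\mathcal L'\otimes\mathcal L'^{-1}$ is constant on $E$, with fiber $P(x,\mathcal L')$. So the commutator of $(x,\mathcal L)$ and $(x',\mathcal L')$ is
$$P(x,\mathcal L')\otimes P(x',\mathcal L)^{-1}.$$
This is the bundle attached to the quadratic form $\pm\det$ on $\mathbb Z^2\otimes N$. Each handle contributes the same factor, so $L\cong L_{\pm Q}$. Reversing the orientation of $N$ changes the sign of $Q$.

Since $X$ is proper and connected, an equivariant structure is determined by the action on the fiber at the origin. That action is trivial for $L_Q$. It is trivial for $L$ because $\Pi$ fixes the trivial bundle. ∎

We use this orientation throughout.

## 7. Proof of the main theorem

Remove $D_1$ from $\Sigma$ and insert a state $s\in H$. By Lemma 4.3 we obtain a $\Pi$-equivariant map $H\to R\Gamma(\mathcal X,\mathcal O)[2g-2]$. By property (b) it has weight one. It is therefore a map
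$$\mathcal Z_g:H\to R\Gamma(X,L_Q)[2g-2]$$
in the derived category of $\Pi$-modules.

**Proposition 7.1.** *We have $\mathcal Z_g(s)=\varepsilon(s)\,\Theta$.*

*Proof.* By Proposition 3.2, $\Theta$ identifies the target with the trivial module $\mathbb C[-2]$. The maps from $H$ to it form the space
$$\bigoplus_{i\le2}\operatorname{Ext}_\Pi^{i-2}(H^i,\mathbb C)=\mathbb C\cdot\varepsilon .$$
So $\mathcal Z_g=c_g\,\varepsilon\,\Theta$ for a constant $c_g$, and $c_0=1$ by our normalization. To find $c_g$ we may forget $\Pi$, insert $\xi$, and restrict to $X_1=G^g$.

Over $X_1$ we use the bundles pulled back from a wedge of $g$ circles, one for each handle. They trivialize $L$. This trivialization agrees with that of 3.1, since the two agree at the origin.

Cut off the handles. They give states $h_i\in R\Gamma(G,\mathcal O)\otimes H$, and
$$\mathcal Z_g(\xi)|_{X_1}=\varepsilon(\xi h_1\cdots h_g).$$
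Only the components of the $h_i$ along $1\in H$ contribute, and each of these is $\mathcal Z_1(\xi)|_G$. Thus $c_g=c_1^g$.

For $g=1$, lift $G$ to $\mathcal G$ as a variety, using $P$. By (a), the circle with holonomy $\gamma\in G$ defines a perfect complex $\mathcal H$ on $G$. Restricting the kernel of $\gamma=(x,\mathcal L)$ to the diagonal imposes $x=0$. Taking cohomology along $E$ then gives the skyscraper at $\mathcal L=\mathcal O$, in degree one [Mum, §13]. The odd line $HH_\bullet(\mathrm{Cl})$ changes the parity. So $\mathcal H$ is the skyscraper $\mathcal O_0$ on $G$, in even degree.

By Lemma 6.3, the torus with insertion $e^\eta$ is the loop of circles given by the derived loop $\gamma\cdot\eta$. By (c), its value is the supertrace of the monodromy of $\mathcal H$ around this loop.

On a line bundle this monodromy is $1$ plus the Atiyah class contracted with $\eta$, up to a universal sign. The bundle $\mathcal O_E(0)$ has multiplier a constant times $t^{-1}$, so its Atiyah class is $\pm\zeta\,d\log t$. Resolve $\mathcal O_0$ by the external product of two copies of $\mathcal O(-0)\to\mathcal O$. The two signs cancel, and the supertrace is
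$$(\eta^1\zeta_1)(\eta^2\zeta_2)=\varepsilon(e^\eta)\,\zeta_1\zeta_2 .$$
A different lift of the loop to $\mathcal G$ multiplies this by $1+O(\eta)$, which has no effect. Proposition 3.2 now gives $c_1=1$. ∎

**7.2.** *Proof of Theorem 1.4.* Work over $M^{\rm fr}_{g,n}\times B\Gamma$ with coefficients in $R_n$. By Lemma 6.3, $\Omega^B_{g,n}(e^{\eta_1},\dots,e^{\eta_n})$ is the value of the closed surface with the $\widehat G$-bundle that has curvature $\eta_i$ in the disk $D_i$ around $p_i$.

Since $\widehat G$ is additive, such bundles are cocycles on $\Sigma$. Ours is
$$\sum_i\eta_i[D_i]=\Big(\sum_i\eta_i\Big)[D_1]+\sum_i\eta_i\big([D_i]-[D_1]\big),$$
where $[D_i]$ is the Thom cocycle of the disk.

Take cochains relative to a point of $\partial D_1$, or equivalently relative to $D_1$. Each difference $[D_i]-[D_1]$ has degree zero on the fibers. It therefore lifts to the truncation $\tau_{\le1}C^\bullet(\Sigma,D_1)=V[-1]$, where its class is $\nu_i$. So the second sum is a family of flat bundles, trivialized on $D_1$, classified by the map
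$$x=\sum\nu_i\otimes\eta_i$$
to the formal completion $\widehat X=V\otimes\widehat G$. The first sum inserts the state $e^{\sum\eta_i}$ in $D_1$.

The lift of Lemma 6.2 gives an equivariant map $\widehat X\to\mathcal X$, and hence an invariant trivialization of $L$ on $\widehat X$. It differs from that of 3.1 by an invariant power series $w(x)$ with $w(0)=1$. Propositions 7.1 and 3.2 give
$$\Omega^B_{g,n}(e^{\eta_1},\dots,e^{\eta_n})=\varepsilon\big(e^{\sum\eta_i}\big)\,(w\vartheta)\Big(\sum\nu_i\otimes\eta_i\Big).$$

The symplectic invariants of two vectors are generated by their pairing, so $w$ is a power series in $Q$. The class $Q(\sum\nu_i\otimes\eta_i)$ is a combination of the classes $\langle\nu_i,\nu_j\rangle\in H^2(M^{\rm fr}_{g,n})$. Up to sign, these are the fiber integrals of $(p_i-p_1)(p_j-p_1)$. They vanish, because the sections are disjoint and have trivial normal bundles. Hence $w$ contributes $1$, and for all $g\ge0$ and $n\ge1$,
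$$\Omega^B_{g,n}(e^{\eta_1},\dots,e^{\eta_n})=\varepsilon\big(e^{\sum\eta_i}\big)\,\vartheta\Big(\sum\nu_i\otimes\eta_i\Big). \tag{2}$$
Proposition 2.4 completes the proof. ∎

## 8. Cusp forms and non-tautological classes

In this last section we use Theorem 1.4 to evaluate the categorical classes.

**8.1.** Let $S_{k+2}$ be the space of level one cusp forms of weight $k+2$. For $f\in S_{k+2}$, the form $f(\rho)\,d\rho\otimes(dz)^k$ on $\mathcal A_1$ decays at the cusp. It defines
$$c_f\in H^1_c(\mathcal A_1;\operatorname{Sym}^kH^1)\cong H_1(SL_2(\mathbb Z);\operatorname{Sym}^kH^1)\cong H_1(\Gamma;\operatorname{Sym}^kH^1).$$
In the A-model, inserting $\xi\otimes c_f$ means sending $p_1$ to $0$, pulling back $f(\rho)\,d\rho\,dz_1\cdots dz_k$ by evaluation at the other points, and pushing forward.

**8.2.** *Proof of Theorem 1.6.* Constant maps contribute zero, since $k>0$. The isogenies of degree $d$ out of $\mathbb C/(\mathbb Z+\sigma\mathbb Z)$ are the maps $z\mapsto az$ to the curves of modulus
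$$\rho=\frac{a\sigma+j}{m},\qquad am=d,\quad 0\le j<m.$$
These loci are cut out transversally. The sum of the pulled back forms is
$$\sum_{a,m,j}\frac{a^{k+1}}{m}\,f\Big(\frac{a\sigma+j}{m}\Big)\,d\sigma\,dz_1\cdots dz_k=\omega_{T_df}.$$
For a normalized eigenform, $\sum_dq^d\,T_df=f(\tau)\cdot f$. This proves the formula.

The form $\omega_f$ extends holomorphically to a smooth compactification, so its class is non-zero on every dense Zariski open subset. The $\psi$-classes vanish on $M_{1,k+1}$, so pullback to the framed space is injective. ∎

**8.3.** We will reduce higher genus to genus two. Let $\mathbb V$ be the standard complex local system on the moduli stack $\mathcal A_2$ of principally polarized abelian surfaces. Fix $b\ge0$, and let $k>0$ be even. Let $\mathbb W$ be the Cartan component of $\operatorname{Sym}^k\mathbb V\otimes(\bigwedge^2\mathbb V)^{\otimes b}$. It has highest weight $(k+b,b)$. The classical branching rule for $SL_2\times SL_2\subset Sp_4$ is
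$$\mathbb W=\bigoplus_{r=0}^{k}\bigoplus_{j=0}^{b}\operatorname{Sym}^{k-r+j}\boxtimes\operatorname{Sym}^{r+j}. \tag{3}$$

For a prime $p$, let $\mathcal S_p$ be the smooth surface parametrizing maps $\varphi:A\to\check E$ of degree $p$ with connected kernel. It has a projection $\pi$ to $\mathcal A_1$, and a finite unramified map $\iota$ onto a Humbert surface in $\mathcal A_2$. Define a flat map $v_\varphi:\operatorname{Sym}^kH^1(\check E)\to\mathbb W$ by projecting $\varphi^*(-)\otimes(\varphi^*\xi)^{\otimes b}$. Put
$$z_p(f)=\iota_*(v_\varphi\,\pi^*c_f)\in H^3(\mathcal A_2;\mathbb W).$$

**Proposition 8.4.** *For fixed $b$ and all large even $k$, some $z_p(f)$ is non-zero on $M_2\subset\mathcal A_2$.*

*Proof.* Fix a set $\mathcal P$ of more than $4(b+2)$ primes. We show that the intersection form on the classes with $p\in\mathcal P$ is definite, and that some combination of them has compact support in $M_2$.

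*Step 1: a partial compactification.* Let $U=\mathcal A_2\cup\partial$ be obtained by adding the degenerations of torus rank one. The divisor $\partial$ is the quotient of the universal elliptic curve $\mathcal E$ by $\pm1$. Let $F$ be the underived direct image of $\mathbb W$ on $U$.

Enlarge $\mathcal S_p$ to $\mathcal S_p'$ by letting $\ker\varphi$ degenerate. Then $\pi:\mathcal S'_p\to\mathcal A_1$ is proper, and its fibers are complete modular curves.

The endomorphism $\varphi^\vee\varphi$ has bounded Hodge norm, so near $\partial$ it preserves the line of the vanishing cycle. In the coordinates $(\tau_{11},\tau_{12},e^{2\pi i\tau_{22}})$, the branches of $\mathcal S'_p$ are therefore
$$p\,\tau_{12}=r\tau_{11}+r',\qquad (r,r')\not\equiv0\pmod p.$$
These branches are transverse to $\partial$ and pairwise disjoint, also for different primes. The map $v_\varphi$ is invariant under the monodromy around $\partial$. So the same formula defines $z_p(f)\in H^3_c(U;F)$.

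*Step 2: the intersection form.* Rescale $v_\varphi$ to preserve Hodge norms. It is non-zero, because a Cartan product of non-zero vectors is non-zero. The number $\int_Uz_p(f)\cup\overline{z_{p'}(f')}$ is a sum over the components of $\mathcal S'_p\times_U\mathcal S'_{p'}$. There are three kinds.

- *The diagonal, when $p=p'$.* The normal bundle is the tensor product of the dual Hodge bundles of $\check E$ and $\ker\varphi$. Its degree $\delta_p$ on a fiber of $\pi$ is negative. The contribution is $\delta_p$ times the Petersson product $(f,f')$, up to a factor of modulus one independent of $p$.
- *Pairs of complementary maps $\varphi,\varphi'$.* Here $v_\varphi$ and $v_{\varphi'}$ land in the orthogonal summands $\operatorname{Sym}^k\boxtimes1$ and $1\boxtimes\operatorname{Sym}^k$ of (3). The contribution is zero.
- *Transverse intersections, where the two targets are isogenous.* These are finitely many modular curves, finite over $\mathcal A_1$ under both projections. By Cauchy–Schwarz, each contributes at most $C\kappa_k\|f\|\|f'\|$. Here $C$ is independent of $k$, and $\kappa_k$ bounds the cosine of the angle between $v_\varphi(dz^k)$ and $v_{\varphi'}(dz^k)$.

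We claim that $\kappa_k\to0$. Let $K$ be the compact form of $Sp_4(\mathbb C)$ preserving the Hodge metric. Realize its irreducible representations as functions on $K$ by pairing with translates of unit highest weight vectors. Cartan products then become products of functions.

Our two vectors become multiples of $\ell^k\mu^b$ and $\ell'^k\mu'^b$. The functions $\ell,\ell'$ come from unit vectors in the lines $\varphi^*H^{1,0}$ and $\varphi'^*H^{1,0}$. The non-zero functions $\mu,\mu'$ come from the primitive parts of $\varphi^*\xi$ and $\varphi'^*\xi$.

The two lines are distinct, and their angle is constant along the curve, being determined by the degree of $\varphi'\varphi^\vee$. Thus $\max|\ell\ell'|<1$, and the $L^2$ product of the two functions decays exponentially in $k$. The $k$-th roots of their norms tend to $\max|\ell|=1$. This proves the claim.

The form on $\bigoplus_{p\in\mathcal P}S_{k+2}$ is therefore a multiple of $\operatorname{diag}(\delta_p)+o(1)$. For large $k$, every non-zero tuple $(f_p)$ gives a class $z=\sum z_p(f_p)$ with $\int_Uz\cup\bar z\ne0$.

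*Step 3: compact support.* Let $s=\dim S_{k+2}\ge1$, so that $\dim H^1_c(\mathcal A_1;\operatorname{Sym}^k)=2s+1$. The complement $Y=U\setminus M_2$ is the union of $\partial$ and the locus of products. We bound the rank of the map $(f_p)\mapsto z|_Y$.

By (3), the group $H^3_c$ of the locus of products has dimension $2s+1$.

On $\mathcal E$, the sheaf $F$ is the local system of monodromy invariants. By (3), each irreducible representation of $SL_2$ occurs in it at most $b+1$ times. Let $R^i$ be its direct images on $\mathcal A_1$. The Leray sequence reads
$$H^2_c(\mathcal A_1;R^1)\to H^3_c(\mathcal E;F)\to H^1_c(\mathcal A_1;R^2).$$
As a representation of $SL_2$, $R^1$ is a subquotient of $F\otimes\mathbb C^2$. So the first group has dimension at most $b+1$.

The representation $R^2$ is a quotient of $F$. The class $z_p(f)|_{\mathcal E}$ is a Gysin image from a torsion multisection, with coefficients in a copy of $\operatorname{Sym}^k$. Its image in the last group therefore lies in the $\operatorname{Sym}^k$-isotypic part, which has dimension at most $(b+1)(2s+1)$.

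The total rank is at most
$$(b+2)(2s+1)+b+1\le4(b+2)s<|\mathcal P|\,s .$$
So some non-zero tuple has $z|_Y=0$. Then $z$ comes from $H^3_c(M_2;\mathbb W)$, and $\int_Uz\cup\bar z\neq0$ forces $\bar z|_{M_2}\ne0$. Hence some $z_p(f_p)$ is non-zero on $M_2$. ∎

**8.5.** *Proof of Theorem 1.7.* The case $g=1$ follows from Theorem 1.6. Let $g\ge2$ and put $b=g-2$. Take $k,p,f$ from Proposition 8.4, and set $m=k+2b$.

By (2) for $(g,n)=(0,2)$, the copairing of the theory is the diagonal class $\delta\in H\otimes H$. Sewing $b$ pairs of boundary circles therefore pulls $\Omega^B_{g,k+1}(\xi\otimes c_f)$ back to
$$\Omega^B_{2,m+1}(\xi\otimes c_f\otimes\delta^{\otimes b}).$$
By Theorem 1.4, it suffices to show that the coefficient $\alpha$ of $q^p$ in this series is non-zero.

Let $B\to M_2$ be the finite cover on which $p_1$ is a Weierstrass point. Let $\mathcal Y$ be the $m$-fold fiber power of the universal curve over $B$. A map of prime degree from a smooth genus two curve to an elliptic curve induces a map of Jacobians with connected kernel. So $\alpha$ is the pushforward, from $\mathcal S_p\times_{\mathcal A_2}\mathcal Y$, of the pullback of $\omega_f$ times $b$ divisor classes. This formula defines $\alpha$ on all of $\mathcal Y$, and shows that it has lowest weight in the mixed Hodge structure.

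The hyperelliptic involutions of the factors give an action of $(\mathbb Z/2)^m$ on $\mathcal Y$. The part of $H^{m+3}(\mathcal Y)$ which is odd under each of them is $H^3(B;\mathbb V^{\otimes m})$. Let
$$\mathrm{pr}:H^{m+3}(\mathcal Y)\to H^3(B;\mathbb W)$$
be the resulting projection. Then $\mathrm{pr}(\alpha)$ is a non-zero multiple of $z_p(f)|_B$, so it is non-zero.

Let $\mathcal Y^\circ$ be the complement of the divisors on which one of the $m$ points is a Weierstrass point, or two of them are equal or conjugate. Suppose that $\alpha$ vanishes on $\mathcal Y^\circ$. Since it has lowest weight, it is then a sum of Gysin images from these divisors [Del, §8.2]. We check that $\mathrm{pr}$ kills all such images.

A class from a Weierstrass divisor is even in the corresponding point. On a diagonal, only classes which are even in the merged point can contribute. These are sums of multiples of the Weierstrass section and of classes pulled back from the other points. The former contribute zero as before. The latter contribute classes containing the invariant tensor in $\mathbb V\otimes\mathbb V$, and $\mathbb W$ does not occur in $\mathbb V^{\otimes(m-2)}$. The conjugate diagonals are translates of the diagonals under the involutions. So $\mathrm{pr}(\alpha)=0$, a contradiction.

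Thus $\alpha|_{\mathcal Y^\circ}\ne0$. On $\mathcal Y^\circ$ the $\psi$-classes are pulled back, up to scalars, from $M_{0,m+6}/S_5$, where they vanish. Hence $\alpha$ remains non-zero after framings are added.

The invariant $\Omega^B_{g,k+1}(\xi\otimes c_f)$ is therefore a non-zero holomorphic function of $\tau$, so its zeros are discrete. By Theorem 1.4 it is pulled back from $M_{g,k+1}$. Its degree $2g-1+k$ is odd, whereas tautological classes have even degree. ∎
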